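\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Mass}{{\rm Mass}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\sig}{{\rm sig}}
\newcommand{\gen}{{\rm gen}}

\newtheorem{thm}{Theorem}
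\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{The mean number of 2-torsion elements in the class groups of $n$-monogenized fields, uniformly in $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the formulas of Bhargava, Hanke, and Shankar for the mean size of the 2-torsion in the class groups of $n$-monogenized cubic fields of height less than $X$ hold, with a power-saving error term, for every individual $n\leq X^{5/14-\epsilon}$. We also prove uniform formulas in every odd degree.
\end{abstract}

\setcounter{tocdepth}{2}
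\tableofcontents

\section{Introduction}

For $S_d$-number fields $K$ of odd degree $d$ and signature $(r_1,r_2)$, the heuristics of Cohen--Lenstra \cite{CL}, Cohen--Martinet \cite{CM}, and Malle \cite{Malle} predict that the 2-torsion subgroup $\Cl_2(K)$ of the class group has mean size $1+2^{1-r_1-r_2}$. For cubic fields ordered by discriminant, the resulting values $5/4$ and $3/2$ were established by Bhargava \cite{B1}. Bhargava, Hanke, and Shankar \cite{BHS} discovered that larger values appear when one averages over cubic fields equipped with a monogenic order of a given index $n$.

We recall their theorem in notation suited to any odd degree $d\geq3$. For a positive integer $n$ and a ring $R$, let $U_n(R)$ be the set of polynomials
$$f(x)=nx^d+f_1x^{d-1}+\cdots+f_d$$
over $R$, and let $\Delta(f)$ be the discriminant of the associated binary form. Suppose that $R$ is $\Z$ or $\Z_p$ and that $\Delta(f)\neq0$. Let $\theta$ be the class of $x$ in $K_f:=(R\otimes\Q)[x]/(f)$. Then $1$ and the elements $\zeta_i:=n\theta^i+f_1\theta^{i-1}+\cdots+f_{i-1}\theta$, for $1\leq i<d$, span an order $R_f$ in $K_f$. We call $f$ {\bf maximal} if $R_f$ is the maximal order.

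An {\bf $n$-monogenized field} of degree $d$ is an irreducible maximal $f\in U_n(\Z)$, taken up to the translations $x\mapsto x+m$ with $m\in\Z$. For $d=3$, this amounts to a cubic field $K$ together with a primitive element $\alpha=n\theta$ of $\cO_K/\Z$ such that $[\cO_K:\Z[\alpha]]=n$; see \cite[\S2.1]{BHS}. Put $\tau(f):=-f_1/(dn)$ and write $f(x+\tau(f))=n(x^d+c_2x^{d-2}+\cdots+c_d)$. The {\bf height} of $f$ is
$$H(f):=\begin{cases}n^4\max\{|3c_2|^3,|27c_3/2|^2\}&\text{if }d=3,\\ n^{2d-2}\max_i|c_i|^{d(d-1)/i}&\text{if }d\geq5.\end{cases}$$
For $d=3$ this is the height used in \cite{BHS}.

A {\bf collection of local specifications for $n$} is a family $\Sigma=(\Sigma_p)_p$, where $\Sigma_p\subset U_n(\Z_p)$ is a nonempty, open and closed, translation-invariant set of maximal polynomials. Let $F_\Sigma(n,X)$ be the set of $n$-monogenized fields of height less than $X$ that lie in every $\Sigma_p$. For $p\mid n$, a maximal $f$ is {\bf sufficiently ramified} at $p$ if its reduction is a constant times a square in $\F_p[x]$. For $d=3$ this agrees with the definition in \cite{BHS}; see \cite[\S4.6]{BHS}. Throughout, we write $n$ as a square times a squarefree integer $k$. We let $\rho(\Sigma)$ be the product, over all $p\mid k$, of the density of sufficiently ramified elements in $\Sigma_p$. Finally, $\Cl_2^+(K)$ denotes the 2-torsion in the narrow class group.

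\begin{thm}[{\cite[Theorem 7]{BHS}}]\label{thBHS}
Let $d=3$, and fix $n$ and $\Sigma$. Assume that, for all large $p$, the set $\Sigma_p$ contains every maximal $f$ that is not totally ramified. Then, as $X\to\infty$:
\begin{itemize}
\item[{\rm (a)}] $|\Cl_2(K)|$ has mean $\frac54+\frac14\rho(\Sigma)+o(1)$ over the totally real fields in $F_\Sigma(n,X)$;
\item[{\rm (b)}] $|\Cl_2(K)|$ has mean $\frac32+\frac12\rho(\Sigma)+o(1)$ over the complex fields in $F_\Sigma(n,X)$;
\item[{\rm (c)}] $|\Cl^+_2(K)|$ has mean $2+\frac12\rho(\Sigma)+o(1)$ over the totally real fields in $F_\Sigma(n,X)$.
\end{itemize}
\end{thm}

By \cite[Theorem 3]{BHS}, the values $5/4$ and $3/2$ return if one averages in addition over all $n\leq cH^\delta$, where $0<\delta\leq1/4$. The exponent $1/4$ is the one that suffices to reach every cubic field. These two results come from different counts, and neither applies to a single index $n$ that grows with~$X$. Does the correction term $\rho(\Sigma)$ still govern the averages for such an $n$? We show here that it does, throughout the range $n\ll X^{1/4}$ and well beyond it.

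\subsection{The averages in Theorem~\ref{thBHS} for an individual $n$ growing with the height}

Since $\Sigma$ must now vary with $n$, we need a measure of its complexity. We say that $\Sigma$ has {\bf level} $Q$ if:
\begin{itemize}
\item for $p\mid Q$, the set $\Sigma_p$ is defined by congruences modulo the $p$-part of $Q$; and
\item for $p\nmid Q$, the set $\Sigma_p$ is defined modulo $p^2$ and contains every $f$ with $p^2\nmid\Delta(f)$.
\end{itemize}
The family of all $n$-monogenized fields has level $1$, as does the family of those with squarefree discriminant.

\begin{thm}[Uniform $n$-monogenic theorem]\label{thmain}
Let $d=3$ and $0<\delta<5/14$. There exists $\eta>0$ such that, for all sufficiently large $X$, every positive integer $n\leq X^\delta$, and every collection $\Sigma$ for $n$ of level at most $X^\eta$:
\begin{itemize}
\item[{\rm (a)}] $|\Cl_2(K)|$ has mean $\frac54+\frac14\rho(\Sigma)+O(X^{-\eta})$ over the totally real fields in $F_\Sigma(n,X)$;
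\item[{\rm (b)}] $|\Cl_2(K)|$ has mean $\frac32+\frac12\rho(\Sigma)+O(X^{-\eta})$ over the complex fields in $F_\Sigma(n,X)$;
\item[{\rm (c)}] $|\Cl^+_2(K)|$ has mean $2+\frac12\rho(\Sigma)+O(X^{-\eta})$ over the totally real fields in $F_\Sigma(n,X)$.
\end{itemize}
The exponent $\eta$ and the implied constants depend only on $\delta$.
\end{thm}

There is no exceptional set of indices, and no hypothesis on the factorization of $n$. When no local conditions are imposed, we obtain an exact criterion for the heuristics to give the right mean.

\begin{thm}\label{thcor}
Let $0<\delta<5/14$, and let $\sigma(k)$ be the sum of the divisors of $k$. Uniformly for $n\leq X^\delta$, the mean of $|\Cl_2(K)|$ over the $n$-monogenized cubic fields of height less than $X$ is:
\begin{itemize}
\item[{\rm (a)}] $\frac54+\frac1{4\sigma(k)}+O(X^{-\eta})$ in the totally real case;
\item[{\rm (b)}] $\frac32+\frac1{2\sigma(k)}+O(X^{-\eta})$ in the complex case.
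\end{itemize}
In particular, for any choice of $n=n(X)\leq X^\delta$, these means tend to the Cohen--Lenstra--Martinet values if and only if the squarefree part of $n$ tends to infinity.
\end{thm}

These estimates may be summed over any set of indices. Summing over all $n\leq X^\delta$, or over the primes in that range, gives $5/4$ and $3/2$. Summing over the squares gives $3/2$ and $2$. Thus the return to the heuristic values in \cite[Theorem 3]{BHS} is caused by the growth of the squarefree part of $n$, and not by the growth of $n$.

The exponent $5/14$ is the limit of our method. We expect the formulas to persist for larger $n$, for instance up to $X^{1/2-\epsilon}$, but we have not proved this.

\subsection{Fields of arbitrary odd degree}

Put $\delta_3:=5/14$, and $\delta_d:=1/(2d-2-d^{-4})$ for odd $d\geq5$. The analogue in degree $d$ of the range $n\ll X^{1/4}$ is $n\ll X^{1/(2d-2)}$, at the top of which $n$ is as large as the other coefficients of $f$. The following theorem covers the whole of that range.

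\begin{thm}\label{thodd}
Let $d\geq3$ be odd and let $0<\delta<\delta_d$. There exists $\eta=\eta(d,\delta)>0$ such that, for all sufficiently large $X$, every $n\leq X^\delta$, and every collection $\Sigma$ for $n$ of level at most $X^\eta$, the fields of signature $(r_1,r_2)$ in $F_\Sigma(n,X)$ satisfy:
\begin{itemize}
\item[{\rm (a)}] the mean of $|\Cl_2(K)|$ is $1+2^{1-r_1-r_2}\bigl(1+\rho(\Sigma)\bigr)+O_{d,\delta}(X^{-\eta})$;
\item[{\rm (b)}] the mean of $|\Cl_2^+(K)|$ is $1+2^{-r_2}+2^{(1-d)/2}\rho(\Sigma)+O_{d,\delta}(X^{-\eta})$.
\end{itemize}
\end{thm}

For $d\geq5$, these main terms were found by Siad \cite{Siad} and Swaminathan \cite{Swam}. For fixed $n$, they proved them to be upper bounds, and to be the true means subject to a conjectural tail estimate; when $n>1$, they assumed that $2$ is unramified. Ho, Shankar, and Varma \cite{HSV} had obtained results of the same kind on average over the leading coefficient. Our concern in this paper is uniformity in $n$.

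\subsection{Method of proof}

In \S\ref{secparam}, we parametrize square roots of the class of the inverse different by pairs $(L,T)$, where $L$ is a unimodular lattice and $T$ is a self-adjoint operator whose matrix has denominator $n$ and rank one modulo $\Z$. This is a form of Swaminathan's parametrization \cite{Swam}, which builds on that of Wood \cite{Wood2}. The rank-one condition is due to Bhargava, Shankar, and Swaminathan \cite{BSS}. Their work is the closest to ours in method: in degree four, they treat large and nearly squarefree leading coefficients by Fourier analysis, and show that the other leading coefficients contribute negligibly in total.

We must treat every $n$ separately. We cover the operators by about $n^{d-1}$ lattices $\Lambda_w$, on each of which the map $T\mapsto n\det(x-T)$ is given by integer polynomials. Two estimates then carry the proof.

First, in \S\ref{secgeom}, we show that we may discard those $\Lambda_w$ that have no short basis. This needs a cusp estimate that loses no power of $n$, which we obtain by letting $\GL_d(\Z/n\Z)$ act on the first nonzero entries of the matrix.

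Second, in \S\ref{secmean}, we sieve to maximal orders. The tail estimate of \cite{BHS} for a given $n$ is deduced from a bound for a sum over all indices of comparable size, so it loses a factor of about $n$. We instead use Hecke's theorem that the class of the different is a square. It produces, above each $f$ that we wish to remove, about $|\Cl_2(K_f)|$ operators that are visible to the geometric sieve of Ekedahl \cite{Ek}. The general plan of passing to points visible to that sieve is due to Bhargava \cite{B2}.

\section{Parametrizations involving unimodular lattices}\label{secparam}

In this section we express $|\Cl_2(K)|$ and $|\Cl_2^+(K)|$ as counts of self-adjoint operators. We write $d=2g+1$, and $R$ denotes $\Z$ or $\Z_p$.

We use the following facts from \cite{Nak,Simon,Wood1}. The order $R_f$ has discriminant $\Delta(f)$, and equals $R[\theta]$ if $n$ is a unit. Maximality at $p$ depends only on $f$ modulo $p^2$, and a maximal $f$ is primitive. If $f$ is primitive, then ${\rm Spec}\,R_f$ is the subscheme of $\PP^1_R$ cut out by $f$, and $I_f:=R_f+R\theta$ is an invertible ideal of $R_f$ with $I_f/R_f\cong R/nR$. In that case the dual of $R_f$ under the trace form is $f'(\theta)^{-1}I_f^{d-2}$.

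\subsection{Self-adjoint operators with denominator $n$}

\begin{nota}\label{notL}{\em
Let $L$ be a free $R$-module of rank $d$ with a unimodular symmetric bilinear form $(\,,\,)$. For a self-adjoint operator $T$ on $L\otimes\Q$, put $f_T(x):=n\det(x-T)$. Given a basis $e_1,\ldots,e_d$ of $L$, let $A$ and $B$ be the symmetric matrices with entries
$$a_{ij}:=(e_i,e_j),\qquad b_{ij}:=(Te_i,e_j).$$
Let $V(L)$ be the set of $T$ with $TL\subset L$, that is, with $B$ integral. Let $V_n(L)$ be the set of $T$ with $(L+TL)/L\cong R/nR$.

Let $\PP_n(L)$ be the set of surjective linear maps $w:L\to R/nR$, up to multiplication by units. Writing $w_i=w(e_i)$, we let $\Lambda_w$ be the set of $T$ such that, for some $\lambda\in R$,
$$b_{ij}\equiv\lambda w_iw_j/n\pmod R\quad\text{for all }i,j.$$
Thus $\Lambda_w$ is a lattice with $\Lambda_w/V(L)\cong R/nR$.
}\end{nota}

\begin{lemma}\label{lemLambda}
The following hold.
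\begin{itemize}
\item[{\rm (a)}] The set $V_n(L)$ consists of those elements of the $\Lambda_w$ for which $\lambda$ is a unit modulo $n$. Each of its elements lies in exactly one $\Lambda_w$.
\item[{\rm (b)}] The map $T\mapsto f_T$ sends $\Lambda_w$ to $U_n(R)$ and is given by polynomials over $R$.
\item[{\rm (c)}] Let $T\in\Lambda_w$. If $f_T$ is primitive, then $T\in V_n(L)$. If $\Delta(f_T)\neq0$, then $L$ is stable under $R_{f_T}$, where $\theta$ acts as $T$.
\end{itemize}
\end{lemma}

\begin{proof}
The radical of $B$ modulo $R$ is $L':=\{x\in L:Tx\in L\}$, and $L/L'\cong(L+TL)/L$. If this quotient is $R/nR$, then $B$ induces a nondegenerate pairing on it, which has the stated shape with $\ker w=L'$. The converse is clear. This proves (a).

Now choose a basis in which $w=(1,0,\ldots,0)$. Then $\Lambda_w$ consists of the matrices $B$ with $nb_{11}\in R$ and all other entries in $R$. Every minor of $xA-B$ has degree at most one in $b_{11}$, so $n$ times such a minor is a polynomial over $R$ in $x$, $nb_{11}$, and the other entries. This gives (b). It also shows that a prime dividing both $n$ and $nb_{11}$ divides $f_T$, and that $n\,{\rm adj}(x-T)$ has integral coefficients. The coefficients of $n\,{\rm adj}(x-T)$ are $n$ and the operators $\zeta_i+f_i$, so (c) follows.
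\end{proof}

\subsection{Parametrization of square roots of the inverse different}

Let $T$ be a self-adjoint operator on a nondegenerate quadratic space over a field $F$ of characteristic not $2$, with separable characteristic polynomial $\phi$. Then the space is free of rank one over $K=F[\theta]=F[x]/(\phi)$, and its form is $\Tr(\beta xy)$ for some $\beta\in K^\times$. The isomorphism classes of such pairs correspond to the classes $\beta\in K^\times/K^{\times2}$, and each pair has automorphism group $K^\times[2]$.

\begin{defn}\label{defS}{\em
Let $K$ be an \'etale algebra over $\Q$ or $\Q_p$, with maximal order $\cO$ and different $\fd$. Let $\cS(K)$ be the set of $\beta\in K^\times/K^{\times2}$ such that $\beta I^2=\fd^{-1}$ for some fractional ideal $I$ of $\cO$.
}\end{defn}

\begin{theorem}[cf.\ \cite{Swam,BSS}]\label{thparam}
Let $f\in U_n(R)$ have nonzero discriminant and be maximal at every prime dividing $n$. Then $\cS(K_f)$ is in bijection with the isomorphism classes of pairs $(L,T)$ such that $L$ is unimodular, $T\in V_n(L)$, $f_T=f$, and $L$ is stable under $\cO$. Each such pair has automorphism group $\cO^\times[2]$. If $f$ is maximal, then stability under $\cO$ is automatic.
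\end{theorem}

\begin{proof}
A fractional ideal $I$ is unimodular for $\Tr(\beta xy)$ exactly when $\beta I^2=\fd^{-1}$. Locally $I$ is principal, so $(I+\theta I)/I$ is trivial at $p\nmid n$ and is isomorphic to $I_f/R_f$ at $p\mid n$. Hence $\theta\in V_n(I)$. The last assertion is Lemma~\ref{lemLambda}(c).
\end{proof}

\begin{nota}\label{notsign}{\em
Let $f\in U_n(\Z)$ be irreducible, and order the real places of $K=K_f$ by the values of $\theta$. The {\bf sign} of $\beta$, or of a corresponding pair $(L,T)$, is the vector $\omega\in\{\pm1\}^{r_1}$ of signs of $\beta$ at these places. Let $h_\omega(f)$ be the number of elements of $\cS(K)$ with sign $\omega$. Put $\sig(\omega):=\sum_j\omega_j$ and $\omega^S:=\prod_{j\in S}\omega_j$, and let
$$\psi(\omega):=\sum_{|S|\text{ even}}i^{|S|}\omega^S={\rm Re}\prod_j(1+i\omega_j)=2^{r_1/2}\cos\bigl(\pi\,\sig(\omega)/4\bigr),$$
where $S$ runs over sets of real places.
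}\end{nota}

\begin{proposition}\label{propclass}
For every irreducible $f\in U_n(\Z)$, we have
$$\sum_\omega h_\omega(f)=2^{r_1+r_2}|\Cl_2(K)|,\qquad \sum_\omega\psi(\omega)h_\omega(f)=2^{r_1+r_2}|\Cl^+_2(K)|.$$
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the group of fractional ideals. The map $K^\times/K^{\times2}\to\mathcal I/\mathcal I^2$ has kernel of size $2^{r_1+r_2}|\Cl_2(K)|$ and cokernel of size $|\Cl_2(K)|$. Hence the kernel of
$$K^\times/K^{\times2}\to\mathcal I/\mathcal I^2\times\{\pm1\}^{r_1}$$
is $2^{r_2}$ times as large as the cokernel, which is the narrow class group modulo squares. Counting the fiber over $(\fd,\omega)$ gives
$$h_\omega(f)=2^{r_2}\sum_\chi\chi(\fd)\,\omega^{S(\chi)}.$$
Here $\chi$ runs over the characters of the narrow class group with $\chi^2=1$, and $S(\chi)$ is the set of real places at which $\chi$ ramifies.

The root number of $\chi$ is $i^{-|S(\chi)|}\chi(\fd)$. It equals $1$, since $L(s,\chi)$ is a Dedekind zeta function or a quotient of two of them. (This is the analytic proof of Hecke's theorem \cite[Theorem 176]{Hecke}; see \cite{Arm}.) So $|S(\chi)|$ is even and $\chi(\fd)=i^{|S(\chi)|}$. Both formulas now follow from the orthogonality of the functions $\omega\mapsto\omega^S$.
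\end{proof}

\subsection{Distinguished elements}

The following notion goes back to Bhargava and Gross \cite{BG}.

\begin{defn}\label{defgen}{\em
A self-adjoint operator $T$ over $F$ with separable characteristic polynomial is {\bf distinguished} if some vector $x\neq0$ satisfies $(x,T^ix)=0$ for $0\leq i\leq d-2$. An operator over $\Q$ is {\bf generic} if its characteristic polynomial is irreducible and it is not distinguished.
}\end{defn}

\begin{lemma}\label{lemdist}
Let $T$ have separable characteristic polynomial $\phi$ and correspond to $\beta$.
\begin{itemize}
\item[{\rm (a)}] $T$ is distinguished if and only if $\beta$ is the class of $c/\phi'(\theta)$ for some $c\in F^\times$. The quadratic space then has determinant $(-1)^gc$ modulo squares.
\item[{\rm (b)}] If $A$ and $B$ both vanish on a subspace of dimension $g$, then $T$ is distinguished.
\end{itemize}
\end{lemma}

\begin{proof}
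By Euler's formula, $\Tr(\theta^i/\phi'(\theta))$ is $0$ for $0\leq i\leq d-2$ and is $1$ for $i=d-1$. So the condition on $x$ says that $\beta x^2=c/\phi'(\theta)$ with $c\in F$. As $K$ is reduced, $x\neq0$ forces $c\neq0$, and then $x$ is a unit. The same formula gives the determinant $(-1)^gc^d$.

For (b), let $W$ be the subspace. Then $TW\subset W^\perp$, and $W$ has codimension one in $W^\perp$. Each of the conditions $Tx\in W,\ldots,T^{g-1}x\in W$, imposed in turn on $x\in W$, lowers the dimension by at most one. A nonzero solution $x$ has $(x,T^ix)=0$ for $i\leq2g-1$.
\end{proof}

\begin{proposition}\label{propdist}
Let $f\in U_n(\Z)$ be irreducible. Then $\cS(K_f)$ has at most two distinguished elements, and their signs satisfy $\sig(\omega)=\pm1$. If $f$ is maximal, then there are two if $f$ is sufficiently ramified at every $p\mid k$, and none otherwise.
\end{proposition}

\begin{proof}
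By Lemma~\ref{lemdist}(a), the only candidates are $\pm n/f'(\theta)$, whose signs alternate. Let $f$ be maximal. Since $\fd^{-1}=f'(\theta)^{-1}I_f^{d-2}$ and $d$ is odd, the candidates lie in $\cS(K_f)$ exactly when $nI_f$ is the square of an ideal.

Let $p^a\parallel n$ with $a\geq1$. Since $I_f/R_f\cong\Z/n\Z$, the $p$-part of $nI_f$ is $(p\fp^{-1})^a$, where $\fp$ is the prime at the point at infinity of $\PP^1(\F_p)$. The exponent of $\fp$ in $(p)$ is $d-\deg\bar f$, and the other exponents are the multiplicities of the irreducible factors of the reduction $\bar f\in\F_p[x]$. So $p\fp^{-1}$ is a square exactly when $\bar f$ is a constant times a square.
\end{proof}

\section{The number of generic operators in the cusp and in skew lattices}\label{secgeom}

From now on we fix $d$, $\delta<\delta_d$, and $(r_1,r_2)$. We take $X$ large and $n\leq X^\delta$. Implied constants may depend on $d$ and $\delta$, and $a\lesssim b$ means that $a\ll_\epsilon X^\epsilon b$ for every $\epsilon>0$.

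In \S\ref{ssavg} we write the number of pairs $(L,T)$ as an integral and state the main result of the section. We prove it by treating the cusp in \S\ref{sscusp} and the rest of the fundamental domain in \S\ref{ssdual}.

\subsection{Reduction theory and averaging}\label{ssavg}

\begin{nota}\label{notY}{\em
Put
$$E:=\frac{d(d+1)}2,\qquad Y:=\bigl(X/n^{2d-2}\bigr)^{1/(d(d-1))},\qquad Y_+:=\lceil Y\rceil,\qquad N:=n^dY_+Y^{E-1}.$$
Let $Z:=\lceil X^\kappa\rceil$, where $\kappa>0$ is sufficiently small in terms of $d$ and $\delta$. A quantity is {\bf negligible} if it is $O(NX^{-\eta})$ for some $\eta=\eta(d,\delta)>0$.

Let $\cR$ be the set of separable $f\in U_n(\R)$ with $r_1$ real roots, $H(f)<X$, and $0\leq\tau(f)<Y_+$. It contains exactly $Y_+$ members of each translation class that it meets.
}\end{nota}

The map
\begin{equation}\label{eqnorm}
f\mapsto(\tau(f)/Y_+,\;c_2/Y^2,\ldots,c_d/Y^d)
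\end{equation}
has constant Jacobian and takes $\cR$ onto a fixed bounded semialgebraic set. Hence $\Vol(\cR)\asymp N$. The hypothesis $n\leq X^\delta$ gives
\begin{equation}\label{eqrange}
nY^5\geq X^{(5-14\delta)/6}\ \text{ if }d=3,\qquad Y\geq n^{-1/(4d^5)}\ \text{ if }d\geq5.
\end{equation}

\begin{cons}\label{consPhi}{\em
Fix a sign $\omega$. Give $W:=\R^{r_1}\times\C^{r_2}$ its Euclidean norm and the quadratic form $\sum\omega_jx_j^2+\sum{\rm Re}(z_j^2)$. Let $G:=\SO(W)$, and let $\cL$ be the set of unimodular lattices in $W$. As $d$ is odd, these lattices form one genus, that of a diagonal form with entries $\pm1$. So $\cL$ is a finite union of quotients $G/\SO(L)$, and a Haar measure on $G$ gives it a finite measure.

Let $V$ be the $E$-dimensional space of self-adjoint operators on $W$, with the measure for which every $V(L)$ has covolume $1$. Write $T=\tau+T_0$ with $\tau$ a scalar and $T_0$ of trace zero, and put
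$$\|T\|:=\max\{|\tau|/Y_+,\;|T_0|/Y\},$$
where $|\cdot|$ is the operator norm.

For $f\in\cR$, let $D(f)\in V$ be multiplication by the real roots of $f$ in increasing order and by the roots in the upper half plane in lexicographic order. Let $G_0:=\{h\in G:|h|<2\}$, and define
$$\Phi(T):=\#\{(h,f)\in G_0\times\cR:T=hD(f)h^{-1}\}.$$
As a function of $(\tau/Y_+,T_0/Y)$, this is a fixed bounded semialgebraic function with bounded support. In particular $\|T\|\ll1$ whenever $\Phi(T)\neq0$.
}\end{cons}

The stabilizer of $D(f)$ in $G$ has order $2^{r_1+r_2-1}$, while an operator with irreducible characteristic polynomial has trivial stabilizer in $\SO(L)$. Also ${\rm O}(W)=G\times\{\pm1\}$. Unfolding therefore gives the following form of Bhargava's averaging formula \cite{B1,BS}. If $\mathcal P$ is any set of isomorphism classes of pairs $(L,T)$ of sign $\omega$, with $T\in V_n(L)$ and with $f_T\in\cR$ irreducible, then
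\begin{equation}\label{eqavg}
|\mathcal P|=\frac1{2^{r_1+r_2-1}\Vol(G_0)}\int_{\cL}\ \sum_{w\in\PP_n(L)}\ \sum_{\substack{T\in\Lambda_w\\(L,T)\in\mathcal P}}\Phi(T)\,dL.
\end{equation}
Note that $|\PP_n(L)|\lesssim n^{d-1}$, and that $\Lambda_w$ has covolume $1/n$.

\begin{defn}\label{deffine}{\em
We say that $w\in\PP_n(L)$ is {\bf fine} if $\Lambda_w$ has a basis of vectors $T$ with $\|T\|\leq Z^{-2}$.
}\end{defn}

\begin{theorem}\label{thfine}
The following integral is negligible:
$$\int_\cL\ \sum_{w\text{\rm\ not fine}}\Bigl(nY_+Y^{E-1}+\#\{T\in\Lambda_w\cap V_n(L):T\text{\rm\ generic},\ \Phi(T)\neq0\}\Bigr)\,dL.$$
\end{theorem}

\begin{cons}\label{consshape}{\em
Every $L\in\cL$ is isometric to its Euclidean dual. By transference, it has a reduced basis with $|e_i|\asymp s_i$, where $s_1\leq\cdots\leq s_d$ are powers of $2$ and $s_is_{d+1-i}=1$. We call $s=(s_i)$ the {\bf shape} of $L$, and we always take the matrices $A$ and $B$ in this basis. Thus $a_{ij}\ll s_is_j$ and $b_{ij}\ll|T|s_is_j$.

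By reduction theory \cite{Borel}, $\cL$ is covered by finitely many rational translates of Siegel sets. On each of these, the shape is comparable to the list of eigenvalues of the torus component. The roots of $\SO_d$ are the nonzero weights of $\wedge^2W$, so the lattices of shape $s$ have measure $O(\varpi(s))$, where
$$\varpi(s):=\prod_{i<j,\ i+j\leq d}s_is_j\ \leq\ s_1.$$
}\end{cons}

\subsection{Cutting off the cusp uniformly in $n$}\label{sscusp}

\begin{proposition}\label{propcusp}
Let $L$ have shape $s$. The number of generic $T\in V_n(L)$ with $\Phi(T)\neq0$ is:
\begin{itemize}
\item[{\rm (a)}] $\lesssim n^dY_+^E\,s_1^{1/g}/\varpi(s)$ in all cases;
\item[{\rm (b)}] $\lesssim N$ if $d=3$, $Y<1$, and $s_1\leq Y/Z$.
\end{itemize}
\end{proposition}

We sort the matrices $B$ according to their first nonzero entries.

\begin{defn}\label{defcorner}{\em
Order the positions $(i,j)$ coordinatewise. A {\bf corner} of $B$ is a minimal position at which $B$ is nonzero. For a corner $c=(u,v)$, let $q_c$ be the denominator of $b_{uv}$. The positions $(u,j)$ and $(j,u)$ with $j\geq v$ are called {\bf free for $c$}. A position is {\bf free} if it is free for some corner.
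}\end{defn}

The set of corners is stable under transposition, and distinct corners lie in distinct columns. Since $q_c\mid n$, there are $\lesssim1$ possibilities for the corners and their denominators.

\begin{lemma}\label{lemcorner}
Fix the corners $c$ and the integers $q_c$. List the positions with $i\leq j$ in a total order refining the coordinatewise order. Let $\ell_{ij}>0$ satisfy $\ell_{ij}\gg1/q_c$ whenever $(i,j)$ is free for $c$. Consider the $T\in V_n(L)$ with these corners and denominators for which each $b_{ij}$ lies in a prescribed interval of length $\ell_{ij}$, which may depend on the earlier entries. Their number is
$$\lesssim n^d\prod_{c=(u,v)}q_c^{1-v}\prod_{\substack{i\leq j\\ \text{\rm free}}}\ell_{ij}\prod_{\substack{i\leq j\\ \text{\rm not free}}}(1+\ell_{ij}).$$
\end{lemma}

\begin{proof}
Let $\cX$ be the set of matrices $(\lambda w_iw_j/n)$ over $\Q/\Z$, with $\lambda$ a unit and $w$ primitive modulo $n$, which have an entry of order $q_c$ at each $c$ and which vanish at every position that is not $\geq$ some $c$. The matrices to be counted are lifts of elements of $\cX$.

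We first bound $|\cX|$. Put $g_i:=\gcd(n,w_1,\ldots,w_i)$, so that $g_0=n$ and $g_d=1$. At a corner $c=(u,v)$ we have $n\mid w_uw_j$ for $j<v$, and hence $n\mid w_ug_{v-1}$. Since $g_v\mid w_v$, it follows that $q_c\mid g_{v-1}/g_v$. The number of vectors $w$ with given $g_i$ is at most
$$\prod_{i=1}^d\frac n{g_i}=n^d\prod_{v=1}^d(g_{v-1}/g_v)^{1-v}.$$
There are $\varphi(n)$ choices of $\lambda$, and each matrix arises from $\varphi(n)$ pairs $(\lambda,w)$. Therefore $|\cX|\lesssim n^d\prod_cq_c^{1-v}$.

Now choose an element of $\cX$ uniformly at random, and condition on its entries before $(i,j)$. The entry at $(i,j)$ always has at most $1+\ell_{ij}$ lifts in a given interval of length $\ell_{ij}$. It suffices to show that the expected number of lifts is $\lesssim\ell_{ij}+1/q_c$ when $(i,j)$ is free for $c=(u,v)$; we may then sum over the entries from last to first. We use the action of $\GL_d(\Z/n\Z)$.

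At the corner itself, multiply $e_u$ by a unit. This preserves $\cX$ and the earlier entries, and it multiplies $b_{uv}$ by the unit or by its square. So each value of $b_{uv}$ has conditional probability $\lesssim1/q_c$. All the values lie in $q_c^{-1}\Z/\Z$, which gives the claim.

At a position $(u,j)$ with $j>v$, replace $e_j$ by $e_j+e_v$. Column $v$ vanishes above row $u$, so only the entries at $(i,j)$ with $i\geq u$, and their transposes, can change. Hence $\cX$ and the earlier entries are preserved. The entry $b_{uj}$ increases by $b_{uv}$, or by $2b_{uv}$ if $j=u$. Its conditional distribution is thus invariant under translation by $2/q_c$, and the expected number of lifts is at most $\ell_{uj}+2/q_c$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{propcusp}:}
(a) Choose $Y_1\asymp Y_+$ with $Y_1\geq1$ so that $|a_{ij}|,|b_{ij}|\leq Y_1s_is_j$. Fix a set of corners and denominators that occurs for some $T$ being counted. Then
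\begin{equation}\label{eqcorner}
1/q_c\leq Y_1s_us_v\quad\text{for every corner }c=(u,v),
\end{equation}
so Lemma~\ref{lemcorner} applies with $\ell_{ij}=2Y_1s_is_j$.

Put $r:=\log Y_1$ and $\gamma_m:=\log(s_{m+1}/s_m)$, so that $\gamma_m=\gamma_{d-m}\geq0$. For a sequence $z$ and $i+j\leq d$, write $z[i,j]:=z_i+\cdots+z_{d-j}$. Then $\gamma[i,j]=-\log(s_is_j)$. We also have $\prod_{i\leq j}s_is_j=1$, and $s_is_j\geq1$ when $i+j>d$. So the bound of Lemma~\ref{lemcorner}, multiplied by $\varpi(s)$, is $\lesssim n^dY_1^Ee^{-S}$, where
$$S:=\sum_{\text{free}}\gamma[i,j]+\sum_{\text{not free}}\min\{\gamma[i,j],r\}+\sum_{c=(u,v)}(v-1)\log q_c-\sum_{i\leq g}\gamma[i,i].$$
Here and below, sums over positions run over $i\leq j$ with $i+j\leq d$, while sums over corners run over all corners. Since $\gamma_1+\cdots+\gamma_g=-\log s_1$, it is enough to prove that
\begin{equation}\label{eqslack}
S\geq\gamma_m-O(1)\quad\text{for }1\leq m\leq g.
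\end{equation}

Write $\gamma_m=x_m+y_m$ with $y_m:=\min\{\gamma_m,r\}$. Let $y_{ij}$ be $y[i,j]$ at a free position and $\min\{y[i,j],r\}$ elsewhere. By \eqref{eqcorner}, a corner with $u+v\leq d$ has $\gamma[u,v]\leq r+\log q_c$. If $x[u,v]>0$, then $y[u,v]\geq r$. So in all cases $x[u,v]\leq\log q_c$. As $y[i,i]=\sum_{j=i}^{d-i}y_{d-j}$, we obtain $S\geq S_x+S_y$, where
$$S_x:=\sum_{\text{free}}x[i,j]+\sum_{\substack{c=(u,v)\\u+v\leq d}}(v-1)x[u,v]-\sum_{m\leq g}2mx_m,\qquad S_y:=\sum_{(i,j)}(y_{ij}-y_{d-j}).$$
Since $y_{ij}\geq\max\{y_i,y_{d-j}\}$, every term of $S_y$ is nonnegative, and the term at $(m,g+1)$ is at least $y_m-y_g$.

Next, regard $S_x$ as a linear form in $x_1,\ldots,x_g$, using $x_m=x_{d-m}$. Let $\cB_m$ be the block of all positions $(i,j)$ with $i\leq m$ and $j\leq d-m$, without the restriction $i\leq j$. The coefficient of $x_m$ is
\begin{equation}\label{eqcoef}
\#\{\text{free positions in }\cB_m\}+\#\{\text{free diagonal positions in }\cB_m\}+\sum_{c=(u,v)\in\cB_m}(u+v-2)-2m.
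\end{equation}
Suppose that $x_m>0$. Then $Y_1s_ms_{d-m}<1$, so $A$ vanishes on $\cB_m$. If $B$ also vanished there, then $T$ would preserve the span of $e_1,\ldots,e_m$, and $f_T$ would be reducible. So $\cB_m$ contains a corner $(u,v)$. The positions $(u,j)$ with $v\leq j\leq d-m$ and $(i,v)$ with $u<i\leq m$ are free, and there are $d+1-u-v$ of them. Hence \eqref{eqcoef} is at least $d-1-2m=2(g-m)$, even without its second term. It follows that
$$S_x\geq x_1+\cdots+x_{g-1},\qquad S_y\geq y_m-y_g.$$
This proves \eqref{eqslack} if $A$ does not vanish on the upper left $g\times g$ block, since then $s_g\gg1$ and $\gamma_g=O(1)$.

Suppose finally that $A$ vanishes on that block. As $T$ is not distinguished, $B$ does not vanish on it, by Lemma~\ref{lemdist}(b). So there is a corner $(u,v)$ with $v\leq u\leq g$, and $(u,u)$ is free. The second term of \eqref{eqcoef} for $m=g$ is then positive, whence $S_x\geq x_1+\cdots+x_g$. The term of $S_y$ at $(u,u)$ is $y_u+\cdots+y_{d-u-1}\geq y_g$, whence $S_y\geq y_m$. This gives \eqref{eqslack} again.

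\medskip
(b) Here $s_1$ is small, so $a_{11}=a_{12}=0$ and $a_{22}=\pm1$. By Lemma~\ref{lemdist}(b) we have $b_{11}\neq0$. Thus $c=(1,1)$ is the only corner, and the first row is free. Now $b_{ij}=\tau a_{ij}+O(Ys_is_j)$ with $\tau\ll1$. So $1/q_c\ll Ys_1^2$, and $b_{22}$ determines $\tau$ to within $O(Y)$. Taken in the order $b_{11},b_{12},b_{22},b_{13},b_{23},b_{33}$, the entries lie in intervals whose lengths are constant multiples of
$$Ys_1^2,\quad Ys_1,\quad1,\quad Y,\quad Y/s_1,\quad Y/s_1^2.$$
The last two are at least $1$. Lemma~\ref{lemcorner} gives the bound $\lesssim n^3Y^5=N$. $\Box$

\subsection{Short dual vectors and proof of Theorem~\ref{thfine}}\label{ssdual}

The lattice dual to $\Lambda_w$ consists of the functionals $\xi(B)=\sum_{i\leq j}\xi_{ij}b_{ij}$ with $\xi_{ij}\in\Z$ such that $n$ divides $\xi(w):=\sum_{i\leq j}\xi_{ij}w_iw_j$.

\begin{lemma}\label{lemgauss}
Let $\xi\neq0$ be an integral quadratic form whose Hessian matrix has elementary divisors $t_1\mid t_2\mid\cdots$, possibly zero. The proportion of $w\in\PP_n(L)$ with $n\mid\xi(w)$ is
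$$\lesssim n^{-1}(n,t_1)^{1/2}(n,t_2)^{1/2}\leq n^{-1/2}(n,t_1)^{1/2}.$$
\end{lemma}

\begin{proof}
At least a proportion $1/\zeta(d)$ of the vectors modulo $n$ are primitive, so we may let $w$ run over all vectors. The proportion is then $n^{-1}\sum_{m\mid n}\sum_{a\in(\Z/m\Z)^\times}\mathcal G(a/m)$, where $\mathcal G(a/m)$ is the mean of $e^{2\pi ia\xi(w)/m}$. Squaring and differencing gives $|\mathcal G(a/m)|^2\leq\prod_j\bigl((m,t_j)/m\bigr)\leq(n,t_1)(n,t_2)/m^2$.
\end{proof}

\begin{lemma}\label{lemcubic}
Let $d=3$, let $L$ have shape $s$, and let $1/s_1\leq P\leq X$. On average over $w\in\PP_n(L)$, the number of $\xi\neq0$ with
$$|\xi_{ij}|\leq P_{ij}:=P/(s_is_j),\qquad\xi(A)\ll Z^2,\qquad n\mid\xi(w)$$
is $\lesssim s_1^{-1}\bigl(Z^2P^5/n+P^2/n^{1/2}\bigr)$.
\end{lemma}

\begin{proof}
First take the $\xi$ for which a given minor $\Delta_{ij}:=\xi_{ij}^2-4\xi_{ii}\xi_{jj}$ is nonzero. The integer $t:=(n,t_1)(n,t_2)$ divides both $n^2$ and $\Delta_{ij}$. Fix $t$. If $\xi_{ii}\xi_{jj}\neq0$, then $\xi_{ij}$ and $\Delta_{ij}$ determine $\xi_{ii}$ and $\xi_{jj}$ up to $\lesssim1$ choices, and $\Delta_{ij}$ takes $O(P_{ii}P_{jj}/t)$ values. If $\xi_{ii}\xi_{jj}=0$, then $t\mid\xi_{ij}^2\neq0$, so $\xi_{ij}$ takes $O(P_{ij}/t^{1/2})$ values. In total there are
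$$\lesssim t^{-1/2}(1+P_{ii})(1+P_{ij})(1+P_{jj})$$
triples $(\xi_{ii},\xi_{ij},\xi_{jj})$.

Let $l$ be the third index. Since $\det A\neq0$, some permutation $\pi$ has $a_{m\pi(m)}\neq0$ for all $m$. Then every $s_ms_{\pi(m)}$ is $\gg1$ and their product is $1$, so $P_{l\pi(l)}\asymp P$. Given the other coefficients, the condition $\xi(A)\ll Z^2$ leaves only $O(Z^2)$ choices for $\xi_{l\pi(l)}$. By Lemma~\ref{lemgauss}, these $\xi$ contribute
$$\lesssim\frac{Z^2}{nP}\prod_{i\leq j}(1+P_{ij})\ll\frac{Z^2P^4}n\,(s_1^{-2}+P)\ll\frac{Z^2P^5}{ns_1}.$$

Now take the $\xi$ for which all three minors vanish. Then $\xi_{ii}=cu_i^2$ and $\xi_{ij}=\pm2cu_iu_j$, where $c\neq0$ is an integer and $u\in\Z^3$ is primitive. Thus $t_1=2|c|$. Put $|u|:=\max_i|u_i|s_i$, so that $|c|\leq P/|u|^2$. For given $u$, the sum of $(n,t_1)^{1/2}$ over $c$ is $\lesssim P/|u|^2$. The vectors $\pm(1,0,0)$ have $|u|=s_1$. All other primitive vectors have $|u|\geq1$, and $O(U^2/s_1+U^3)$ of them have $|u|\leq U$. Summing over dyadic $U\ll P^{1/2}$, we find that these $\xi$ contribute
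$$\lesssim n^{-1/2}\bigl(P/s_1^2+P^{3/2}\bigr)\ll P^2/(n^{1/2}s_1),$$
as required.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thfine}:}
Let $D_w$ be the number of nonzero vectors in the dual of $\Lambda_w$ with dual norm at most $CZ^2$, where $C$ is a large constant. We use Minkowski's second theorem and transference \cite[Chapter VIII]{Cassels}. They show that $w$ is fine if $D_w=0$, and that $\Lambda_w$ has $O(nY_+Y^{E-1}(1+D_w))$ points with $\|T\|\ll1$. So the integrand is $\lesssim N\overline D$, where $\overline D$ is the mean of $D_w$ over $w$. A vector counted by $D_w$ satisfies
\begin{equation}\label{eqdual}
\xi_{ij}\ll Z^2/(Ys_is_j),\qquad\xi(A)\ll Z^2.
\end{equation}

Suppose first that $d\geq5$ or $Y\geq1$. Put $Y_-:=\min\{1,Y\}$ and $s_0:=Y_-^{gE}/Z$. There are $O((\log(2/s_1))^{g-1})$ shapes with given $s_1$. By Proposition~\ref{propcusp}(a) and the bound $\varpi(s)\leq s_1$, the lattices with $s_1\leq s_0$ contribute $\lesssim NZ^{-1/g}$.

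For $s_1>s_0$, the bound \eqref{eqdual} gives $\xi_{ij}\ll Z^4Y^{-1}Y_-^{-2gE}$. If $Y\geq Z^5$, this forces $\overline D=0$. If $Y<Z^5$, then $n\geq X^{1/(2d)}$, and Lemma~\ref{lemgauss} gives
$$\overline D\lesssim\bigl(Z^4Y_-^{-dE}\bigr)^{E+1}n^{-1/2}\leq Z^{4E+4}n^{-1/4}.$$
Here we used \eqref{eqrange} and $E(E+1)\leq d^4$. For small $\kappa$, the right side is at most a negative power of~$X$.

Suppose now that $d=3$ and $Y<1$, so that $\varpi(s)=s_1$. By Proposition~\ref{propcusp}(b), the lattices with $s_1\leq Y/Z$ contribute $\lesssim N/Z$. For each of the $O(\log X)$ other shapes, apply Lemma~\ref{lemcubic} with $P\asymp Z^2/Y$. The contribution is
$$\lesssim N\bigl(Z^2P^5/n+(P^5/n)^{1/2}\bigr).$$
By \eqref{eqrange}, $P^5/n\ll Z^{10}X^{-(5-14\delta)/6}$. So this too is negligible when $\kappa$ is small. $\Box$

\section{The mean number of $2$-torsion elements for each individual $n$}\label{secmean}

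Put $M:=Z^{1/8}$. Let $\cF_\Sigma$ be the set of irreducible $f\in U_n(\Z)\cap\cR$ lying in every $\Sigma_p$. Let $h_\omega^\gen(f)$ be the number of elements of $\cS(K_f)$ that have sign $\omega$ and are not distinguished. Theorem~\ref{thodd} will follow from the next two counts.

\begin{theorem}\label{thcount}
Let $\Sigma$ have level $Q\leq M$, and put $N_\Sigma:=\Vol(\cR)\prod_p\Vol(\Sigma_p)$. Then, up to negligible errors:
\begin{itemize}
\item[{\rm (a)}] $|\cF_\Sigma|=N_\Sigma$;
\item[{\rm (b)}] $\displaystyle\sum_{f\in\cF_\Sigma}h^\gen_\omega(f)=\bigl(2^{r_2}+2^{1-r_1}\psi(\omega)\bigr)N_\Sigma$ for every sign $\omega$.
\end{itemize}
\end{theorem}

We impose the conditions at primes $p\leq M$ in \S\ref{sscubes}, and those at primes $p>M$ in \S\ref{sstail}. The constant in (b) is evaluated in \S\S\ref{ssmass}--\ref{ssvol}.

\subsection{Counting in cubes}\label{sscubes}

\begin{cons}\label{conscube}{\em
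Let $\Lambda$ be either $U_n(\Z)$, with the coordinates $f_i$, or a lattice $\Lambda_w$ with $w$ fine, with the coordinates given by a basis as in Definition~\ref{deffine}. Partition $\Lambda$ into {\bf cubes} of side $Z$, and keep those whose solid versions meet $\cR$ or the support of $\Phi$, respectively. Each point of $\Lambda$ has an associated $f\in U_n(\Z)$. By Lemma~\ref{lemLambda}(b), $f$ is an integer polynomial in the coordinates. Taking a vertex of one of our cubes as origin, the coefficients of this polynomial are $\ll X^{O(1)}$.
}\end{cons}

A cube in $\Lambda_w$ has diameter $O(1/Z)$ for $\|\cdot\|$. The image under \eqref{eqnorm} of a cube in $U_n(\Z)$ has diameter $O(Z/(n\min\{Y,Y^d\}))$. This is also $O(1/Z)$, by \eqref{eqrange} if $Y<1$, and because $(nY)^{d(d-1)}\geq X$ if $Y\geq1$. The $\epsilon$-neighborhood of the boundary of a fixed bounded semialgebraic set has volume $O(\epsilon)$. Hence, if a set $\mathcal A$ has proportion $\nu+O(e)$ in each cube, with $0\leq\nu\leq1$, then
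\begin{equation}\label{eqcubes}
|\mathcal A\cap\cR|=\bigl(\nu+O(e+Z^{-1})\bigr)\Vol(\cR),\quad\text{respectively}\quad\sum_{T\in\mathcal A}\Phi(T)=\bigl(\nu+O(e+Z^{-1})\bigr)\,n\!\int_V\Phi.
\end{equation}

\begin{lemma}\label{lemdisc}
The polynomial $\Delta$ is irreducible over $\C$, both on $U_n$ and on $V$. On $U_n(\Z)$, it takes a value prime to $p$ for every $p$. On $\Lambda_w$, it does so for every $p>d$ with $p\nmid n$. If $p>d$ and $p\mid n$, it does so for all but a proportion $O(1/p)$ of the $w$.
\end{lemma}

\begin{proof}
Irreducibility on $U_n$ is classical. An irreducible factor of $\Delta$ on $V$ is invariant under the connected semisimple group $\SO_d$. By restriction to diagonal operators, it is then a polynomial in the coefficients of $f_T$. This gives irreducibility on $V$.

In $U_n(\Z)$, take $f$ whose reduction is irreducible of degree $d$ if $p\nmid n$, and of degree $d-1$ if $p\mid n$. For $p\nmid n$ we have $\Lambda_w\otimes\Z_p=V(L_p)$, where $L_p:=L\otimes\Z_p$, and we take $T$ diagonal with distinct eigenvalues modulo $p$.

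For $p\mid n$, lift $w$ to a vector of $L_p$ by unimodularity. Outside a proportion $O(1/p)$ of the $w$, the number $(w,w)$ is a unit, so $L_p=\Z_pw\perp L'$. Let $T$ be $1/n$ on $w$, and diagonal on $L'$ with eigenvalues $t_i\in\Z_p$ that are distinct modulo $p$. Then $T\in\Lambda_w\otimes\Z_p$, and $f_T=(nx-1)\prod(x-t_i)$ has unit discriminant.
\end{proof}

For $\Lambda=U_n(\Z)$ or any $\Lambda_w$, let $\nu_p(\Lambda)$ be the density of points with $f\in\Sigma_p$, and let $\nu'_p(\Lambda)$ be the density of points with $p^2\mid\Delta(f)$. For $p\nmid n$, the latter condition is that $p^2$ divide the discriminant of $f/n$, which is an irreducible polynomial independent of $n$. So Lemma~\ref{lemdisc} gives
\begin{equation}\label{eqnu}
\nu_p'(\Lambda)\ll(p,n)/p^2,
\end{equation}
where in the case of $\Lambda_w$ we average over all $w\in\PP_n(L)$.

\begin{proposition}\label{propsmall}
In each cube, the proportion of points with $f\in\Sigma_p$ for all $p\leq M$ is $\prod_p\nu_p(\Lambda)+O(e(\Lambda))$. Here $e(U_n(\Z))\lesssim1/M$, and the mean of $e(\Lambda_w)$ over all $w$ is $\lesssim1/M$.
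\end{proposition}

\begin{proof}
Let $q$ be the product of the primes $p\leq M$ with $p\nmid Q$ and $f\notin\Sigma_p$. The sum of $\mu(m)$ over the divisors $m\leq M$ of $q$ equals $1$ if $q=1$. If $q>1$, we pair $m$ with $mp$ for a fixed $p\mid q$. This bounds the sum in absolute value by the number of divisors of $q$ in $(M,M^2]$.

For $m\leq M^2$, the condition $m\mid q$ and the conditions at $p\mid Q$ are together defined modulo $Qm^2\leq M^5$. They thus hold in a cube with their expected density, up to $O(M^5/Z)$. Since $1-\nu_p\leq\nu'_p$ for $p\nmid Q$, we obtain the result with
$$e(\Lambda):=M^7/Z+\sum_{m>M}\mu(m)^2\prod_{p\mid m}\nu'_p(\Lambda).$$
By the Chinese remainder theorem, the $\nu'_p(\Lambda_w)$ are independent as $w$ varies. So \eqref{eqnu} bounds the sum, or its mean, by $O_\epsilon\bigl(\sum_{m>M}m^{\epsilon-2}(m,n)\bigr)$ for every $\epsilon>0$. It is therefore $\lesssim1/M$.
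\end{proof}

As in \cite{B2}, for $p\nmid n$ we say that $T\in V(L_p)$ is {\bf strongly divisible} at $p$ if $p^2\mid\Delta(f_{T'})$ for all $T'\equiv T\pmod p$.

\begin{proposition}\label{propexc}
The following points make a negligible contribution to $\int_\cL\sum_{w\text{\rm\ fine}}\sum_{T\in\Lambda_w}\Phi(T)\,dL$:
\begin{itemize}
\item[{\rm (a)}] those that are not generic;
\item[{\rm (b)}] those with $p\mid\Delta(f_T)$ for some $p>M$ dividing $n$;
\item[{\rm (c)}] those that are strongly divisible at some $p>M$ not dividing $n$.
\end{itemize}
The number of $f\in U_n(\Z)\cap\cR$ that are reducible, or that have the property in {\rm (b)}, is also negligible.
\end{proposition}

\begin{proof}
By \eqref{eqcubes}, it suffices to bound proportions in cubes.

(a) Let $p\nmid2n$, and let $\phi\in\F_p[x]$ be monic and separable of degree $d$, with $j$ irreducible factors. Multiplying $\beta$ by a nonresidue in $\F_p$ changes the determinant of $\Tr(\beta xy)$. So the operators on $L/pL$ with characteristic polynomial $\phi$ form $2^{j-1}$ orbits under $\SO(L/pL)$, each with stabilizer of order $2^{j-1}$. Their total number is independent of $\phi$, and exactly one orbit is distinguished, by Lemma~\ref{lemdist}(a).

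Hence a proportion $\gg1$ of the operators modulo $p$ have irreducible characteristic polynomial, and a proportion $\gg1$ are separable and not distinguished. Operators with reducible $f_T$ avoid the first set, and distinguished operators avoid the second. The large sieve \cite[\S12.1]{Serre}, applied with the primes $p\leq Z^{1/2}$ not dividing $2n$, bounds their proportion in a cube by $\lesssim Z^{-1/2}$. The same argument applies to reducible $f$.

(b) A nonzero polynomial of bounded degree over $\F_p$ vanishes on a proportion $O(1/p+1/Z)$ of a cube. Now apply Lemma~\ref{lemdisc} to the $O(\log X)$ primes $p>M$ dividing $n$.

(c) This is the geometric sieve with explicit dependence on the coefficients; cf.\ \cite{BHB}. After a bounded unimodular change of coordinates, which enlarges the cube by a bounded factor, the leading coefficient of $\Delta$ as a polynomial in $x_1$ is a nonzero integer $a\ll X^{O(1)}$. The primes dividing $a$ are treated as in (b).

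As $\Delta$ is irreducible, the resultant of $\Delta$ and $\partial\Delta/\partial x_1$ with respect to $x_1$ is a nonzero polynomial in $x_2,\ldots,x_E$. For all but a proportion $O(1/Z)$ of the choices of these coordinates, its value is a nonzero integer $\ll X^{O(1)}$. At a strongly divisible point, $p$ divides both $\Delta$ and $\partial\Delta/\partial x_1$, so it is one of the $O(\log X)$ prime factors of this integer. For each such $p>M$ with $p\nmid a$, only a proportion $O(1/M)$ of the values of $x_1$ satisfy $p\mid\Delta$.
\end{proof}

\subsection{Uniformity estimates}\label{sstail}

Let $\cW$ be the set of irreducible $f\in U_n(\Z)\cap\cR$ that are maximal at every prime dividing $2n$, and that satisfy $p^2\mid\Delta(f)$ for some $p>M$ with $p\nmid n$.

\begin{theorem}\label{thtail}
The following quantities are negligible:
\begin{itemize}
\item[{\rm (a)}] $\sum_{f\in\cW}|\cS(K_f)|$, and hence also $|\cW|$;
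\item[{\rm (b)}] the number of isomorphism classes of pairs $(L,T)$, with $T\in V_n(L)$ and $f_T\in\cW$, such that $L$ is an invertible $R_{f_T}$-module.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lemstrong}
Let $p>d$ with $p\nmid n$. Suppose that $T\in V(L_p)$ has $\Delta(f_T)\neq0$ and is not strongly divisible. Then $L_p$ is free of rank one over $\Z_p[T]$. If moreover $\Z_p[T]$ is maximal, then $p^2\nmid\Delta(f_T)$.
\end{lemma}

\begin{proof}
Up to a unit, $\Delta(f_T)$ is the Gram determinant of $1,T,\ldots,T^{d-1}$ for the trace form. If these operators were dependent modulo $p$, then that determinant would be divisible by $p^2$ throughout the residue class of $T$. So they are independent, $T$ has a cyclic vector modulo $p$, and Nakayama's lemma gives the first claim.

Suppose that $\Z_p[T]$ is maximal, and let $j$ be the number of distinct roots of $f_T$ in $\overline\F_p$. Since $p>d$, the ramification is tame, so $\Delta(f_T)$ has valuation $d-j$. The Gram matrix has rank at most $j$ modulo $p$. So $d-j\geq2$ would make $T$ strongly divisible.
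\end{proof}

\noindent{\bf Proof of Theorem~\ref{thtail}:}
(a) Let $f\in\cW$, with $p$ as in the definition of $\cW$. By Theorem~\ref{thparam}, each element of $\cS(K_f)$ gives a pair $(L,T)$ in which $L$ is stable under the maximal order. If $L_p$ were free over $\Z_p[T]$, then $\Z_p[T]$ would be maximal. So Lemma~\ref{lemstrong} shows that $T$ is strongly divisible at $p$.

By Proposition~\ref{propclass}, which is where Hecke's theorem enters, $|\cS(K_f)|\geq2^{r_1+r_2}\geq4$. By Proposition~\ref{propdist}, at least half of these pairs are generic. We count the generic pairs by \eqref{eqavg}, one sign at a time. The contribution of the $w$ that are not fine is negligible by Theorem~\ref{thfine}, and that of the fine $w$ is negligible by Proposition~\ref{propexc}(c).

(b) Fix $f\in\cW$. A pair as in (b) is given by $\beta\in K_f^\times$ and an invertible ideal $I$ of $R_f$ such that $\beta I^2$ is the trace dual of $R_f$. The ratio of two possible values of $\beta$ generates the square of an ideal of the maximal order $\cO$. So at most $|\cS(K_f)|$ classes $\beta$ occur modulo squares.

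For given $\beta$, the ideal $I$ is determined up to an invertible ideal whose square is $R_f$. The number of such ideals is $\prod_p|(\cO_p^\times/R_{f,p}^\times)[2]|$. Only odd primes dividing $\Delta(f)$ contribute. For these, the Sylow $2$-subgroup of $\cO_p^\times$ is generated by at most $d$ elements, so each factor is at most $2^d$. The product is therefore $\lesssim1$, and (b) follows from (a). $\Box$

\subsection{Local mass formulas}\label{ssmass}

\begin{defn}\label{defmass}{\em
Let $L\in\cL$ and let $f\in U_n(\Z_p)$ be maximal. The {\bf local mass} $\Mass_p(f)$ is the sum of $1/|\Stab(T)|$ over the $\SO(L_p)$-orbits of $T\in V_n(L_p)$ with $f_T=f$.
}\end{defn}

The masses turn out to depend on neither $n$ nor $f$. For other computations of $2$-adic masses, see \cite{Siad}.

\begin{theorem}\label{thmass}
We have $\Mass_p(f)=1$ for odd $p$, and
$$\Mass_2(f)=2^{d-2}\Bigl(1+2^{-g}\sqrt2\,\cos\bigl(\pi\,\sig(\omega)/4\bigr)\Bigr).$$
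\end{theorem}

\begin{proof}
The set $\cS(K_f)$ consists of the generators of $\fd^{-1}$ modulo $\cO^{\times2}$, and it has $|2|_p^{-d}|\cO^\times[2]|$ elements. Since ${\rm O}(L_p)=\SO(L_p)\times\{\pm1\}$, Theorem~\ref{thparam} gives $\Mass_p(f)=2|2|_p^{-d}\Pi$. Here $\Pi$ is the probability that $\cO$, with the form $\Tr(\beta xy)$, is isometric to $L_p$ for a random generator $\beta$ of $\fd^{-1}$. For odd $p$ there are two unimodular lattices of rank $d$, and scaling by a nonresidue exchanges them. So $\Pi=1/2$.

A unimodular $\Z_2$-lattice $L'$ of rank $d$ has a diagonal form $\langle u_1,\ldots,u_d\rangle$. It is classified by whether its determinant is $\pm1$ modulo $8$, together with $\sum u_j$ modulo $8$ \cite[Chapter 15, \S7]{CS}. Let $t$ be the number of $u_j\equiv1\pmod4$ minus the number of $u_j\equiv3\pmod4$. Modulo $8$, the sum $\sum u_j$ is $t$ if the determinant is $\pm1$, and is $t+4$ otherwise. So we may use $t$ modulo $8$ as the second invariant. It satisfies
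\begin{equation}\label{eqbrown}
e^{\pi it/4}=2^{-d/2}\sum_{x\in L'/2L'}i^{(x,x)}.
\end{equation}
The lattice $L_2$ has determinant $\pm1$ and $t\equiv\sig(\omega)$.

We now average \eqref{eqbrown} over $\beta=u\beta_0$ with $u\in\cO^\times$. If $x\notin2\cO$, then $4/x^2$ has valuation at least $2$ in some field factor of $K_f$. The additive character $u\mapsto i^{\Tr(u\beta_0x^2)}$ is then nontrivial on the maximal ideal of that factor, so its mean over the units is zero. Hence $e^{\pi it/4}$ has mean $2^{-d/2}$.

Replacing $\beta$ by $-\beta$ negates $t$. It follows that each of the values $t\equiv\pm1$ has probability $(1+2^{-g})/4$, and each of the values $t\equiv\pm3$ has probability $(1-2^{-g})/4$. Replacing $\beta$ by $5\beta$ fixes $t$ and changes the first invariant. So $\Pi$ is half of the probability that $t\equiv\sig(\omega)$, which gives the formula.
\end{proof}

\subsection{Volume computations and proof of Theorem~\ref{thodd}}\label{ssvol}

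Fix $L\in\cL$, and normalize the Haar measures on $G$ and on each $\SO(L_p)$ by one invariant top form defined over $\Q$. The Tamagawa number of $\SO_d$ is $2$ \cite{Weil}; that is,
\begin{equation}\label{eqtam}
\Vol(\cL)\prod_p\Vol(\SO(L_p))=2.
\end{equation}
We give $V(L_p)$ and $U_n(\Z_p)$ volume $1$. The following change of variables is standard; cf.\ \cite{BG,BS}.

\begin{proposition}\label{propjac}
There is a constant $\cJ\in\Q^\times$ such that
\begin{align*}
\int_V\Phi&=|\cJ n^{-d}|\,\Vol(G_0)\Vol(\cR),\\
\Vol\{T\in V_n(L_p):f_T\in\Sigma_p\}&=|\cJ n^{-d}|_p\,\Vol(\SO(L_p))\int_{\Sigma_p}\Mass_p(f)\,df.
\end{align*}
\end{proposition}

\begin{proof}
Let $\phi\mapsto T_\phi$ be a local section of the characteristic polynomial map over the separable polynomials. The Jacobian of $(h,\phi)\mapsto hT_\phi h^{-1}$ depends on neither $h$ nor the section. We may compute it over an algebraic closure, with $T_\phi$ diagonal with eigenvalues $t_i$. Conjugation contributes a constant times $\prod_{i<j}(t_i-t_j)$, and passing from the $t_i$ to the coefficients of $\phi$ divides by the same product. So the Jacobian is a constant $\cJ$, which is rational since the action and the measures are defined over $\Q$. The factor $n^{-d}$ comes from $\phi=f/n$.
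\end{proof}

\noindent{\bf Proof of Theorem~\ref{thcount}:}
(a) By \eqref{eqcubes} and Proposition~\ref{propsmall}, the number of $f\in U_n(\Z)\cap\cR$ lying in $\Sigma_p$ for all $p\leq M$ is $N_\Sigma$, up to a negligible error. If such an $f$ is not in $\cF_\Sigma$, then it is reducible, or it has the property in Proposition~\ref{propexc}(b), or it lies in $\cW$. All three sets are negligible.

(b) By Theorem~\ref{thparam}, the sum equals \eqref{eqavg}, where $\mathcal P$ is the set of generic pairs of sign $\omega$ with $f_T\in\cF_\Sigma$. By Theorem~\ref{thfine}, we may restrict to fine $w$.

We claim that we may then extend the inner sum to all $T\in\Lambda_w$ with $f_T\in\Sigma_p$ for every $p\leq M$. Consider a new point $T$, with $\Phi(T)\neq0$, that is of none of the three kinds in Proposition~\ref{propexc}. Then $f_T$ is maximal at all $p\leq M$ and at all $p\mid n$. In particular it is primitive, so $T\in V_n(L)$ by Lemma~\ref{lemLambda}(c). Since $T$ is new, $f_T\notin\Sigma_p$ for some $p>M$, and hence $f_T\in\cW$. The module $L$ is invertible over $R_{f_T}$ at the primes where $f_T$ is maximal, and it is invertible at the remaining primes by Lemma~\ref{lemstrong}. So the claim follows from \eqref{eqavg} and Theorem~\ref{thtail}(b).

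Now apply \eqref{eqcubes} and Proposition~\ref{propsmall}, and use Theorem~\ref{thfine} to restore to the main term the $w$ that are not fine. Up to a negligible error, we obtain
$$\frac{\int_V\Phi}{2^{r_1+r_2-1}\Vol(G_0)}\int_\cL\ \sum_{w\in\PP_n(L)}n\prod_p\nu_p(\Lambda_w)\,dL.$$
By Lemma~\ref{lemLambda} and the Chinese remainder theorem, the integrand equals
$$\prod_p\Vol\{T\in V_n(L_p):f_T\in\Sigma_p\},$$
which is independent of $L\in\cL$. Proposition~\ref{propjac}, Theorem~\ref{thmass}, \eqref{eqtam}, and the product formula turn the main term into
$$\frac{2\cdot2^{d-2}}{2^{r_1+r_2-1}}\Bigl(1+2^{-g}\sqrt2\,\cos\bigl(\pi\,\sig(\omega)/4\bigr)\Bigr)N_\Sigma=\bigl(2^{r_2}+2^{1-r_1}\psi(\omega)\bigr)N_\Sigma.\qquad\Box$$

\medskip
\noindent{\bf Proof of Theorem~\ref{thodd}:}
Assume that $Q\leq M^{1/3}$. We first show that the number of $f\in\cF_\Sigma$ that are sufficiently ramified at every $p\mid k$ is $\rho(\Sigma)N_\Sigma$, up to a negligible error. This is trivial if $\rho(\Sigma)=0$. Otherwise, these $f$ are cut out by a collection of level $Qk^2$, so Theorem~\ref{thcount}(a) applies if $k\leq M^{1/3}$.

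If $k>M^{1/3}$, then $k$ has a divisor $k'>M^{1/3}$ that is either prime or at most $M^{2/3}$. The $f$ in question satisfy $k'\mid\Delta(f)$. By Lemma~\ref{lemdisc}, this condition has density $\lesssim M^{-1/3}$, and it holds on a proportion $\lesssim M^{-1/3}$ of each cube. So both the count and $\rho(\Sigma)N_\Sigma$ are negligible.

By Proposition~\ref{propdist}, each of these $f$ has two distinguished elements in $\cS(K_f)$, both with $\psi(\omega)=2^{(r_1-1)/2}$, and the other $f\in\cF_\Sigma$ have none. By orthogonality, $\sum_\omega\psi(\omega)=2^{r_1}$ and $\sum_\omega\psi(\omega)^2=2^{2r_1-1}$. So Proposition~\ref{propclass} and Theorem~\ref{thcount}(b) give, up to negligible errors,
\begin{align*}
\sum_{f\in\cF_\Sigma}|\Cl_2(K_f)|&=2^{-r_1-r_2}\bigl(2^{r_1+r_2}+2+2\rho(\Sigma)\bigr)N_\Sigma,\\
\sum_{f\in\cF_\Sigma}|\Cl_2^+(K_f)|&=2^{-r_1-r_2}\bigl(2^{r_1+r_2}+2^{r_1}+2^{(r_1+1)/2}\rho(\Sigma)\bigr)N_\Sigma.
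\end{align*}
The coefficients of $N_\Sigma$ are the means asserted in the theorem.

It remains to bound $N_\Sigma$ from below. The primes dividing $Q$ contribute at least $Q^{-d}$ to $\prod_p\Vol(\Sigma_p)$. For the other primes, $\Vol(\Sigma_p)\geq p^{-d}$ by Lemma~\ref{lemdisc}, and $\Vol(\Sigma_p)\geq1-O((p,n)/p^2)$ by \eqref{eqnu}. Hence $N\lesssim Q^dN_\Sigma$. If $\eta$ is small enough and $Q\leq X^\eta$, then all our negligible errors are $O(N_\Sigma X^{-\eta})$. Each $n$-monogenized field being averaged occurs exactly $Y_+$ times in $\cF_\Sigma$, so dividing by the count in Theorem~\ref{thcount}(a) completes the proof. $\Box$

\subsection{Deduction of Theorems~\ref{thmain} and \ref{thcor}}

\noindent{\bf Proof of Theorem~\ref{thmain}:}
Take $d=3$ in Theorem~\ref{thodd}, with $(r_1,r_2)=(3,0)$ and $(1,1)$. $\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{thcor}:}
Let $\Sigma_p$ consist of all maximal polynomials, so that $\Sigma$ has level $1$. By \cite[\S4.6]{BHS}, the sufficiently ramified elements have density $1/(p+1)$ in $\Sigma_p$ for each $p\mid n$. Thus $\rho(\Sigma)=1/\sigma(k)$, and Theorem~\ref{thmain} applies. $\Box$

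\begin{rem}{\em
By Theorem~\ref{thcount}(a) and the densities in \cite[\S4.6]{BHS}, the family in Theorem~\ref{thcor} has size $\asymp X^{5/6}n^{-1/3}\prod_{p^2\mid n}(1-1/p)$ in each signature. These are the weights to use when summing over a set of indices, as in the introduction.
}\end{rem}

\begin{rem}{\em
Theorem~\ref{thmain} contains Theorem~\ref{thBHS}, even when $\Sigma$ has no finite level. Take $P>n$ large. At all $p>P$, replace $\Sigma_p$ either by the set of all maximal $f$ or by the set of $f$ with $p^2\nmid\Delta(f)$. The two resulting collections have finite level and the same value of $\rho$, and $\Sigma$ lies between them. By Theorem~\ref{thcount}(a) and \eqref{eqnu}, the ratio of the sizes of the two families tends to $1+O(1/P)$. Now let $P\to\infty$.
}\end{rem}

\addcontentsline{toc}{section}{Index of notation}
\begin{center}
{\bf\large Index of notation}\\[.1in]
\begin{tabular}{|l|p{3.7in}|l|}
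\hline
{\bf Notation}&{\bf Description}&{\bf In}\\
\hline\hline
$A$, $B$&Matrices of the forms $(x,y)$ and $(Tx,y)$.&N\ref{notL}\\ \hline
$E$, $N$, $Y$, $Y_+$, $Z$&Dimension of $V$ and size parameters.&N\ref{notY}\\ \hline
$\cF_\Sigma$, $M$&The polynomials being counted; the sieve cutoff.&\S\ref{secmean}\\ \hline
$h_\omega(f)$, $\psi(\omega)$&Count of $\cS(K_f)$ by sign; weight for $\Cl_2^+$.&N\ref{notsign}\\ \hline
$\cL$, $\Phi$&Space of unimodular lattices; averaging weight.&C\ref{consPhi}\\ \hline
$\Lambda_w$, $V_n(L)$&Sets of operators of rank at most one modulo $\Z$.&N\ref{notL}\\ \hline
$\cR$&Real polynomials of height less than $X$.&N\ref{notY}\\ \hline
$s$, $\varpi(s)$&Shape of a lattice; bound for its measure.&C\ref{consshape}\\ \hline
$\cS(K)$&Square classes $\beta$ with $\beta I^2=\fd^{-1}$.&D\ref{defS}\\ \hline
\end{tabular}
\end{center}

\end{document}
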